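\documentclass[oneside,12pt]{amsart}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,bbm,enumerate}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{acor}[atheorem]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bF}{\mathbb F}
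\newcommand{\bT}{\mathbb T}
\newcommand{\LG}{\mathbb L\Gamma}
\newcommand{\ps}{\mathsf p}
\newcommand{\ex}{{\textstyle\bigwedge}}
\newcommand{\triv}{\mathbbm 1}

\title[Cohomology of the Iwahori--Hecke algebras]{The Hochschild cohomology and the cohomology ring of the Iwahori--Hecke algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{16E40, 20C08 (primary), 20J06, 18G10 (secondary)}
\keywords{Iwahori--Hecke algebras, Hochschild cohomology, divided powers, Turner doubles}

\begin{document}

\begin{abstract}
We compute the Hochschild cohomology groups of the Iwahori--Hecke algebras of type $A$ with $q\neq1$, and of all their blocks, in every degree and over every field.
We also determine their cohomology rings, together with the underlying cochain algebras.
In odd characteristic, and for $q\neq-1$, the cohomology ring is a regrading of that of a symmetric group.
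Both results come from a structure theorem: the Turner double that governs the blocks of weight $d$ is Koszul dual to the $d$-th divided power of a derived preprojective algebra.
\end{abstract}

\maketitle

\section{Introduction}

The homology of an augmented algebra is $\Tor_\ast(\triv,\triv)$, where $\triv$ is the trivial module, and it is now known to stabilise in many families.
These include the Temperley--Lieb algebras~\cite{BH}, the Brauer and partition algebras~\cite{BHP21,BHP23}, and the Iwahori--Hecke algebras~\cite{Hep,Mos}.
For the Brauer and partition algebras, Boyd, Hepworth and Patzt proceed by comparison with the group algebra of the symmetric group, which is a retract.
The Iwahori--Hecke algebras are instead deformations of that group algebra.
They come with no comparison map, no coproduct and no centraliser subgroups.
In this paper we determine two invariants that are classically computed with such tools, namely Hochschild cohomology and the ring structure on cohomology.

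Let $k$ be a field of characteristic $p\geq0$ and let $q\in k^\times$.
The \emph{Iwahori--Hecke algebra} $\cH_n$ has generators $T_1,\dots,T_{n-1}$, subject to the braid relations and $(T_i-q)(T_i+1)=0$.
Each $T_i$ acts on $\triv$ by $q$, and we write $H^\ast(\cH_n)=\Ext^\ast_{\cH_n}(\triv,\triv)$.
Let $e\geq2$ be the least integer with $1+q+\dots+q^{e-1}=0$.
We assume that $e$ exists, since otherwise $\cH_n$ is semisimple.
The blocks of $\cH_n$ are labelled by an $e$-core $\kappa$ and an integer $d\geq0$, the \emph{weight} of the block, with $n=|\kappa|+ed$.
Blocks of equal weight are derived equivalent~\cite{CR}, and we write $B_d$ for any block of weight $d$.

When $p=0$, Benson, Erdmann and Mikaelian~\cite{BEM} computed the ring $H^\ast(\cH_n)$, and Linckelmann~\cite{Lin} proved that $\HH^\ast(\cH_n)$ is finitely generated.
The Hochschild cohomology has been computed for blocks of weight one~\cite{EH} and for tame blocks~\cite{ES}.
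If $p=0$ or $d<p$, then $B_d$ is derived equivalent to a wreath product; see~\cite{EK2}.
The real difficulty is therefore the case $0<p\leq d$, which for symmetric groups is the case of non-abelian defect.

Our first answer is expressed through the homology of Eilenberg--Mac Lane spaces.
Let $K(k,h)$ be the simplicial vector space whose normalised complex is $k$ in degree $h$, and put
\[
 \Phi_h(x,y)=\sum_{a,i}\dim\pi_i\Sym^aK(k,h)\,x^ay^i.
\]
These series are known from Cartan's computation of $H_\ast(K(\bZ,h);k)$; see~\cite{Car,Tou14}.
One has $\Phi_1=1+xy$, and $\Phi_{h+1}$ is obtained from $\Phi_h$ by substituting, factor by factor,
\[
 1+z\longmapsto\frac1{1-zy},\qquad
 \frac1{1-z}\longmapsto\prod_{r\geq0}\frac{1+z^{p^r}y}{1-z^{p^{r+1}}y^2}.
\]
If $p=0$ the last product is to be read as $1+zy$.

\begin{atheorem}\label{thmA}
Suppose that $q\neq1$.
Put $\nu(s)=2\lfloor s/e\rfloor+1$, and let $g=g(m,s)$ be the largest power of $p$ dividing both $m$ and $s$, with $g=1$ if $p=0$.
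Then $\sum_{d,i}\dim\HH^i(B_d)\,u^dt^i$ is equal to
\[
 \prod_{m\geq1}\Bigg(\frac1{(1-u^m)^{e-1}}
 \prod_{\substack{s\geq1\\ e\nmid s}}\ \prod_{h=\nu(s/g)}^{\nu(s)}
 \Phi_h(u^mt^{2s},t^{-1})\,\Phi_{h+1}(u^mt^{2s},t^{-1})\Bigg).
\]
Consequently $\sum_{n,i}\dim\HH^i(\cH_n)\,z^nt^i$ is obtained by setting $u=z^e$ and multiplying by the generating function $\prod_m(1-z^{em})^e/(1-z^m)$ for $e$-cores.
\end{atheorem}

For example, take $e=3$ and $d=2$, which gives the principal block of $\cH_6$.
The dimensions of $\HH^0,\dots,\HH^7$ are $9,4,4,5,6,6,6,7$ when $p=0$, and $9,4,4,5,6,7,8,8$ when $p=2$.
In the excluded case $q=1$ we have $\cH_n=k\fS_n$, whose Hochschild cohomology is the sum of the cohomologies of the centralisers; see~\cite{BKL}.

Our second result uses the derived functors, in the sense of Dold and Puppe~\cite{DP}, of the divided power $\Gamma^dV=(V^{\otimes d})^{\fS_d}$.
Let $B$ be an algebra with a non-negative grading, which we call \emph{height}.
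Choose a simplicial vector space $K$ with $\pi_\ast K=B$.
The product of $B$ is induced by a map $K\otimes K\to K$ that is unique up to homotopy.
So the composite $\Gamma^dK\otimes\Gamma^dK\to\Gamma^d(K\otimes K)\to\Gamma^dK$ makes
\[
 \LG^d(B)=\pi_\ast\Gamma^dK
\]
into an algebra, graded by height, that depends only on $B$.

The ring $H^\ast(\cH_e)$ is $k[\xi]\otimes\ex[\eta]$ if $e\geq3$, and is $k[\eta]$ with $\xi=\eta^2$ if $e=2$.
Here $\eta$ and $\xi$ have degrees $2e-3$ and $2e-2$.
We give them heights $1$ and $2$, and \emph{weights} $2e-2$ and $2e$.
Weights pass additively to $\LG^d$, and we define the degree of a class to be its weight minus its height.

\begin{atheorem}\label{thmB}
Let $d=\lfloor n/e\rfloor$.
There is an isomorphism of graded algebras
\[
 H^\ast(\cH_n)\cong\LG^d\big(H^\ast(\cH_e)\big).
\]
More precisely, there is an explicit simplicial algebra $C$, depending only on $e$ and $k$, such that the cochain algebra $\REnd_{\cH_n}(\triv)$ is quasi-isomorphic to the normalised chain algebra of $\Gamma^dC$, graded by weight minus height.
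\end{atheorem}

If $p=0$, the right hand side is $(H^\ast(\cH_e)^{\otimes d})^{\fS_d}$, and we recover the ring of~\cite{BEM}.
The theorem includes the case $q=1$, $e=p$.
Since the ring $\LG^d(B)$ does not depend on the weights, we obtain a comparison with the symmetric groups after all.

\begin{acor}\label{corC}
Suppose that $p$ is an odd prime and $e\geq3$.
Then there is an isomorphism of algebras
\[
 H^\ast(\cH_n)\cong H^\ast(\fS_{p\lfloor n/e\rfloor};k)
\]
that preserves degrees modulo $2$.
\end{acor}

In particular, Quillen's stratification by elementary abelian subgroups~\cite{Qui} describes the spectrum of $H^\ast(\cH_n)$, and Guerra's presentation~\cite{Gue} describes its products.

Turner~\cite{Tur} conjectured, and Evseev and Kleshchev~\cite{EK2} proved, that $B_d$ is derived equivalent to an explicit graded algebra $D$, the \emph{Turner double}.
Everything above rests on the following description of $D$.
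In it, $k\Pi$ is a simplicial model of the derived preprojective algebra of type $A_{e-1}$ (Definition~\ref{def-Pi}), $M_d$ denotes $d\times d$ matrices, and $N$ denotes normalised chains.

\begin{atheorem}\label{thmD}
Let $P=N\Gamma^d(M_d(k\Pi))$ and let $S$ be its part of weight zero.
Then $\REnd_P(S)$ is quasi-isomorphic to $D$ with zero differential.
The bounded derived category of finite-dimensional graded $D$-modules is equivalent to the category of perfect weight-graded $P$-modules.
\end{atheorem}

\subsection{Outline, and relation to earlier work}
Section~\ref{sec-background} recalls the Turner double and locates the trivial module among its representations.
Section~\ref{sec-koszul} isolates the form of Koszul duality that we need; for closely related statements see~\cite{WAK}.
Section~\ref{sec-doubles} proves Theorem~\ref{thmD}, whose case $d=1$ is the known duality between zigzag algebras and derived preprojective algebras~\cite{EL}.
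Theorem~\ref{thmB} follows in Section~\ref{sec-B}.
In Section~\ref{sec-necklaces} we use Donkin's theorem on invariants of quivers to identify the Hochschild complex of $P$ with a simplicial ring of symmetric functions.
Section~\ref{sec-A} computes its homotopy groups and proves Theorem~\ref{thmA}.

Several ingredients have precedents.
Symmetric products underlie Nakaoka's work on symmetric groups~\cite{Nak}, and Touz\'e~\cite{Tou13} connected Dold--Puppe functors with Schur algebras.
Our use of the cyclic nerve follows the computation by Hesselholt and Madsen for truncated polynomial algebras~\cite{HM}.
The ring of Section~\ref{sec-necklaces} is a relative of Kaledin's polynomial Witt vectors~\cite{Kal}, and Proposition~\ref{prop-free} is in the spirit of work of Goerss and Turner on simplicial Hopf algebras~\cite{GT}.

\section{Hecke algebras and Turner doubles}\label{sec-background}

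We fix $d\geq1$, the case $d=0$ being trivial, and put $J=\{1,\dots,e-1\}$.
The ground ring is $k$, or $\bZ$ where we say so.

\subsection{Conventions}
A \emph{weighted} object has an extra grading $X=\bigoplus X(w)$.
Weights are preserved by differentials and simplicial operators, they add under tensor products, and they introduce no signs.
For weighted objects, $\Hom$ and the dual $X^\ast$ mean the sums of their homogeneous parts.
We use two standard facts about simplicial modules that are free over the ground ring.
\begin{itemize}
\item Weak equivalences are homotopy equivalences, so they are preserved by any functor applied degreewise~\cite{DP}. The same holds for cosimplicial modules.
\item If $R$ is a simplicial algebra, then $NR$ is a dg algebra under the shuffle product. By the Eilenberg--Zilber theorem, bar and Hochschild complexes over $NR$ may be formed degreewise over $R$. In particular $NX\otimes^L_{NR}NY\simeq N(X\otimes_RY)$ if $X$ is degreewise projective.
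\end{itemize}

\subsection{Schur algebras}
Let $A_0=\prod_{j\in J}M_d(k)$ and $S=\Gamma^dA_0$.
Thus $S$ is the product of the algebras $\bigotimes_jS(d,d_j)$ with $\sum d_j=d$, where $S(d,d_j)$ is a classical Schur algebra.
If $Y$ is an $A_0$-module and $F$ is one of the functors $\Gamma^d$, $\ex^d$, $\otimes^d$, then $FY$ is an $S$-module.

\begin{lem}\label{lem-schur}
Let $X$ be a right $A_0$-module and let $Y,Y'$ be left $A_0$-modules, all free of finite rank over the ground ring.
\begin{enumerate}[(a)]
\item The $S$-module $\Gamma^dY$ is projective, and the natural maps
\begin{align*}
 \Gamma^dX\otimes_SFY&\longrightarrow F(X\otimes_{A_0}Y),\\
 F\Hom_{A_0}(Y,Y')&\longrightarrow\Hom_S(\Gamma^dY,FY')
\end{align*}
are isomorphisms. This also holds over $\bZ$, and with left and right exchanged.
\item The natural map $\Gamma^d\Hom_{A_0}(Y,Y')\to\RHom_S(\ex^dY,\ex^dY')$ is a quasi-isomorphism.
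\item The algebra $S$ has finite global dimension, and its simple modules are absolutely simple.
\end{enumerate}
\end{lem}

\begin{proof}
Evaluation identifies $S$-modules with strict polynomial functors of total degree $d$ in $|J|$ variables~\cite{FS,Kra}.
Part (a) is then the Yoneda lemma.
Parts (b) and (c) reduce to the case of one variable.
There (b) is the Ringel self-duality of the Schur algebra~\cite{Don93,Kra}, and (c) holds because Schur algebras are split quasi-hereditary.
\end{proof}

We will apply this lemma to weighted modules one weight at a time.

\subsection{Turner doubles}
The \emph{zigzag algebra} $Z$ is the $\bZ$-algebra with the following basis: orthogonal idempotents $1_j$ in degree $0$, elements $\alpha_{jl}\in1_jZ1_l$ for $|j-l|=1$ in degree $1$, and elements $c_j\in1_jZ1_j$ in degree $2$, where $j,l\in J$.
The only non-zero products of basis elements of positive degree are $\alpha_{jl}\alpha_{lj}=c_j$.
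Put $A=M_d(Z)=A_0\oplus A_1\oplus A_2$.

\begin{defn}[The Turner double {\cite{Tur,EK1,KM}}]\label{def-double}
Form the algebra $A^{\otimes d}$ and its $\fS_d$-action using the Koszul sign rule.
Let $D_\bZ\subseteq(A^{\otimes d})^{\fS_d}$ be the span of the shuffle products $\gamma\ast z_1\ast\dots\ast z_r$, where $0\leq r\leq d$, $\gamma\in\Gamma^{d-r}A_0$ and $z_i\in A_1\cup A_2$.
This is a graded subalgebra, and we put $D=k\otimes D_\bZ$.
\end{defn}

The algebra $D_\bZ$ is called $D_Q(d,d)$ in~\cite{EK1,EK2}, and the description just given is that of~\cite{KM}.
The degree zero part of $D$ is $S$.
It contains a weight idempotent $1_\lambda$ for each family $\lambda=(\lambda_{a,j})_{1\leq a\leq d,\,j\in J}$ of non-negative integers with sum $d$.

\begin{thm}[Evseev--Kleshchev {\cite{EK2}}]\label{thm-EK}
Let $\rho$ be a Rouquier $e$-core for the weight $d$.
The block with core $\rho$ and weight $d$ is Morita equivalent to $D$.
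Hence, by~\cite{CR}, every block of weight $d$ is derived equivalent to $D$.
\end{thm}

We need one feature of this equivalence.
It is constructed so that the $1_\lambda$ correspond to Gelfand--Graev idempotents, which are defined from certain words $\mathbf l^j$, $j\in J$.
The word $\mathbf l^j$ lists each element of $\bZ/e$ once, and its last letter minus its first letter is $j$.
Let $\mathbf l(\lambda)$ be the concatenation, over all $(a,j)$, of the words obtained from $\mathbf l^j$ by repeating each letter $\lambda_{a,j}$ times.
If a module $M$ over the block corresponds to a $D$-module $X$ with $1_\lambda X\neq0$, then the formal character of $M$ contains a word $\mathbf i\,\mathbf l(\lambda)$ in which $\mathbf i$ has the residue content of $\rho$.

\subsection{The trivial module}
Let $\varepsilon$ be a primitive idempotent in the factor of $A_0$ indexed by $e-1$, and let $L=A_0\varepsilon$.
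We regard $\ex^dL$ as a $D$-module through the projection $D\to S$.

\begin{prop}\label{prop-trivial}
If $\lfloor n/e\rfloor=d$, then $\REnd_{\cH_n}(\triv)\simeq\REnd_D(\ex^dL)$ as dg algebras.
\end{prop}

\begin{proof}
For an $e$-core $\kappa$, let $\kappa^+$ be obtained by adding $ed$ nodes to its first row.
We claim that the Specht module of shape $\kappa^+$ has the class, in the Grothendieck group, of a simple module $M_\kappa$, and that $\REnd(M_\kappa)$ is independent of $\kappa$.
The module $M_\emptyset$ is the trivial module of $\cH_{ed}$.
Every core is reached from $\emptyset$ by steps $\kappa\subset\kappa'$ that add all the addable nodes of some residue $i$.
Consider such a step, adding $m>0$ nodes, and suppose that $M_\kappa$ exists.
Note that $\kappa$ has no removable $i$-nodes.

The set $\{\kappa_a-a\}_{a\geq1}$ is closed under subtracting $e$ and has maximum $\kappa_1-1$.
An addable node in row $a$ has content $\kappa_a-a+1\leq\kappa_1$, and this number lies outside the set.
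Hence $i\not\equiv\kappa_1-1$ modulo $e$.
The addable and removable nodes of $\kappa^+$ have the same rows and residues as those of $\kappa$, except for two further nodes of residue $\kappa_1-1$ when $\kappa_1=\kappa_2$.
So $\kappa^+$ has no removable $i$-nodes, and adding its $m$ addable $i$-nodes gives $\kappa'^+$.

Write $\mathsf E$ and $\mathsf F$ for $i$-restriction and $i$-induction.
By the branching rule, $\mathsf EM_\kappa=0$ and $\mathsf F^{m+1}M_\kappa=0$, while $M_{\kappa'}=\mathsf F^{(m)}M_\kappa$ has the required class.
This module is simple by~\cite[Proposition~5.20]{CR}.
The derived equivalence of~\cite[Theorem~6.4]{CR} is given by a complex of bimodules with terms $\mathsf F^{(m+r)}\mathsf E^{(r)}$, so it takes $M_\kappa$ to a shift of $M_{\kappa'}$.
This proves the claim.

The trivial module of $\cH_n$ is $M_{(n-ed)}$, so it remains to identify the simple $D$-module $X$ corresponding to $M_\rho$.
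It is an $S$-module, since the positive part of $D$ is nilpotent.
Suppose that $1_\lambda X\neq0$.
Then $\mathbf i\,\mathbf l(\lambda)$ is the residue sequence of a standard tableau of shape $\rho^+$.
A core is the only partition with its content, so the first $|\rho|$ entries fill $\rho$, and the others lie along the first row.
Thus each letter of $\mathbf l(\lambda)$ is one more than the previous letter.
This forces every non-zero $\lambda_{a,j}$ to equal $1$ and to have $j=e-1$.
So $X$ is the determinant module $\ex^dL$.
\end{proof}

\section{The principle of Koszul duality}\label{sec-koszul}

Koszul duality is usually stated over a semisimple base.
Our base is $S$, so we give a version in which finite global dimension takes the place of semisimplicity.

\begin{thm}\label{thm-koszul}
Let $P=\bigoplus_{w\geq0}P(w)$ be a weighted dg algebra with each $P(w)$ finite-dimensional.
Suppose that $S=P(0)$ lies in degree $0$ and satisfies Lemma~\ref{lem-schur}(c).
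Let $Q\to S$ be a semi-projective resolution of right $P$-modules, and put $E=\Hom_P(Q,Q)$.
\begin{enumerate}[(a)]
\item The functor $Q\otimes_P-$, from perfect weighted left $P$-modules to weighted $E$-modules, induces quasi-isomorphisms on all complexes $\RHom$.
\item There is an isomorphism $\HH_\ast(E)\cong\HH_\ast(P)^\ast$ that respects degrees and weights.
\end{enumerate}
\end{thm}

\begin{proof}
Let $G$ be a right $P$-module quasi-isomorphic to a finite-dimensional $S$-module, placed in weight $0$, that generates the bounded derived category of $S$.
Put $F=\REnd_P(G)$.
We claim that composition
\begin{equation}\label{eq-comp}
 \RHom_P(G,M')\otimes^L_F\RHom_P(M,G)\longrightarrow\RHom_P(M,M')
\end{equation}
is a quasi-isomorphism whenever $M$ lies in weights $\geq0$ and is finite-dimensional in each, and $M'$ lies in weights $\leq0$.

The map is a quasi-isomorphism if $M$ is replaced by a weight shift of $G$, or by anything in the thick subcategory that these generate.
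That subcategory contains $M/M^{>w}$, where $M^{>w}$ is the submodule of weights greater than $w$.
The module $M^{>w}$ has a resolution in weights greater than $w$, and the homology of $F$ lies in weights $\leq0$.
So for $M^{>w}$ both sides of~\eqref{eq-comp} are acyclic in weights $\geq-w$.
Letting $w$ grow proves the claim.

For (a), take $G=Q$, $M=P$ and $M'=P^\ast$.
We get $Q^\ast\otimes^L_EQ\simeq P^\ast$.
The dual statement is that the action map $P\to\RHom_E(Q,Q)$ is a quasi-isomorphism, and (a) follows.

For (b), apply the claim to the enveloping algebra $P^{\mathrm{en}}=P^{\mathrm{op}}\otimes P$, with $G=Q^\ast\otimes Q$, $M=P$ and $M'=P^\ast$.
This is allowed because $S^{\mathrm{en}}$ has finite global dimension, and $S$ has a finite injective resolution.
The K\"unneth theorem gives $F\simeq E^{\mathrm{en}}$.
Since $Q$ has finite-dimensional homology, $G\to\Hom_k(Q,Q)$ is a quasi-isomorphism.
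We therefore have equivalences of $E$-bimodules
\[
 \RHom_{P^{\mathrm{en}}}(P,G)\simeq\Hom_P(Q,Q)=E,\qquad
 \RHom_{P^{\mathrm{en}}}(G,P^\ast)\simeq(Q\otimes_PQ^\ast)^\ast\simeq E.
\]
So~\eqref{eq-comp} reads $E\otimes^L_{E^{\mathrm{en}}}E\simeq(P\otimes^L_{P^{\mathrm{en}}}P)^\ast$.
\end{proof}

\section{Turner doubles and divided powers}\label{sec-doubles}

A \emph{pointed category} is a category enriched in pointed sets, with base points written $0$.
Its algebra has the non-zero morphisms as a basis.

\begin{defn}\label{def-Pi}
Let $\Pi$ be the simplicial pointed category on the object set $J$ that is freely generated by the following morphisms.
\begin{itemize}
\item For $|j-l|=1$, a $0$-simplex $a_{jl}$ of weight $1$ from $l$ to $j$.
\item For each $j$, a $1$-simplex $t_j$ of weight $2$ from $j$ to itself, whose two faces are $a_{j,j-1}a_{j-1,j}$ and $a_{j,j+1}a_{j+1,j}$. A product involving an index outside $J$ is read as $0$.
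\end{itemize}
Put $R=M_d(k\Pi)$ and $P=N\Gamma^dR$.
\end{defn}

In each simplicial degree, $\Pi$ is free on the degeneracies of the $a_{jl}$ and $t_j$.
The parts of $R$ and $P$ of weight zero are $A_0$ and $S$.
In each weight $\Pi$ is a finite simplicial set, so each $P(w)$ is finite-dimensional.

\begin{lem}\label{lem-weight-one}
Over $\bZ$ we have $\Ext^\ast_{NR}(A_0,A_0)\cong A$ as graded algebras, and $A_w$ lowers weight by $w$.
\end{lem}

\begin{proof}
Let $\Omega$ be the dg path algebra on the $a_{jl}$ and $t_j$, with $\partial t_j$ the difference of the two faces.
Filter the evident map $\Omega\to N\bZ\Pi$ by the number of letters $t$.
On associated graded objects it is the shuffle map from the tensor algebra on the chains of the generators to the chains of their tensor algebra.
Hence it is a quasi-isomorphism.

The algebra $\Omega$ is free with quadratic differential, so it is a cobar construction.
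Its $\Ext$ algebra has a basis consisting of the idempotents and of classes $\alpha_{jl}$ and $c_j$ dual to the generators, with product dual to $\partial$.
So the non-zero products of positive degree are $\alpha_{jl}\alpha_{lj}=\pm c_j$.
Since $J$ is a tree, the signs can be removed by rescaling the basis.
Passing to matrices gives the lemma.
\end{proof}

\begin{prop}\label{prop-ext}
There is an isomorphism of graded algebras $\Ext^\ast_P(S,S)\cong D$, extending the identity of $S$, under which $D_w$ lowers weight by $w$.
\end{prop}

\begin{proof}
We work over $\bZ$ and with right modules.
Let $W\to A_0$ be the diagonal of the bar resolution of $A_0$ over $R$, relative to $A_0$.
In each simplicial degree, $W$ is induced from the $A_0$-module $\overline W=W\otimes_RA_0$.
The cosimplicial module $V=\Hom_{A_0}(\overline W,A_0)$ has cohomology $A$, by Lemma~\ref{lem-weight-one}.

The map $\Gamma^dW\to S$ is a weak equivalence.
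By Lemma~\ref{lem-schur}(a), $\Gamma^dW$ is in each degree the projective module $\Gamma^d\overline W\otimes_S\Gamma^dR$.
It follows that $S\otimes^L_PS\simeq N\Gamma^d\overline W$, and then that
\[
 \Ext^\ast_P(S,S)\cong H^\ast\Hom_S(N\Gamma^d\overline W,S)\cong H^\ast(\Gamma^dV).
\]

Since $A$ is free, $V$ is homotopy equivalent to the dual of $\bigoplus_wK(A_w^\ast,w)$.
For a finitely generated free module $U$, the algebras $\pi_\ast\Sym K(U,1)$ and $\pi_\ast\Sym K(U,2)$ are the exterior and divided power algebras on $U$; see~\cite{DP,Tou14}.
The elements of $U$ are primitive, and this determines the coproducts.
Dualising, we find that
\begin{equation}\label{eq-decalage}
 H^\ast(\Gamma^dV)\cong\bigoplus_{a+b+c=d}\Gamma^aA_0\otimes\ex^bA_1\otimes\Sym^cA_2,
\end{equation}
compatibly with the multiplication of the divided power algebra $\Gamma V$.
The displayed summand has degree $b+2c$, and it lowers weight by $b+2c$.

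To identify the Yoneda product, extend scalars along $P\to N(R^{\otimes d})$.
By Lemma~\ref{lem-schur}(a), this takes $S\simeq N\Gamma^dW$ to $N(W^{\otimes d})\simeq A_0^{\otimes d}$.
The shuffle map identifies $N(R^{\otimes d})$ with $(NR)^{\otimes d}$ up to quasi-isomorphism.
We thus obtain a ring homomorphism
\[
 \Ext^\ast_P(S,S)\longrightarrow\Ext^\ast_{(NR)^{\otimes d}}(A_0^{\otimes d},A_0^{\otimes d})=A^{\otimes d}.
\]
Under adjunction it is the map on $\Ext_P^\ast(S,-)$ induced by $S\subseteq A_0^{\otimes d}$.
In other words, it is the map $H^\ast(\Gamma^dV)\to H^\ast(V^{\otimes d})$ induced by inclusion.
It is injective, because its source is torsion-free and the inclusion splits rationally.
The inclusion takes the multiplication of $\Gamma V$ to the shuffle product, so by~\eqref{eq-decalage} its image is exactly $D_\bZ$.

All the complexes and cohomology groups above are free over $\bZ$.
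The statement over $k$ therefore follows by base change.
\end{proof}

Write $D^{\mathrm{dg}}$ for $D$ regarded as a weighted dg algebra with zero differential, where $D_w$ has cohomological degree $w$ and weight $-w$.
A complex of graded $D$-modules becomes a weighted $D^{\mathrm{dg}}$-module as follows.
Place the part of cohomological degree $i$ and internal degree $w$ in degree $i+w$ and weight $-w$, and multiply the differential there by $(-1)^w$.
This is an isomorphism of categories.
It identifies complexes of homomorphisms up to signs.
On maps $f$ of degree $i$ and \emph{even} weight, the identification multiplies $f$ by $(-1)^{iw}$ in internal degree $w$, and it preserves composition and differentials exactly.

\begin{proof}[Proof of Theorem~\ref{thmD}]
Let $E$ be as in Theorem~\ref{thm-koszul}, and grade it by cohomological degree plus weight.
By Proposition~\ref{prop-ext}, its cohomology is concentrated in grading $0$.
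Truncation gives quasi-isomorphisms of dg algebras $E\leftarrow\tau_{\leq0}E\to D^{\mathrm{dg}}$.

By Theorem~\ref{thm-koszul}(a), the functor $Q\otimes_P-$ embeds the perfect weighted $P$-modules in the derived category of graded $D$-modules.
Since $P$ is projective over $S$ in each degree, we have
\begin{equation}\label{eq-image}
 Q\otimes_P(P\otimes_SX)\simeq X
\end{equation}
for every finite-dimensional $S$-module $X$.
The modules $P\otimes_SX$ are perfect by Lemma~\ref{lem-schur}(c).
Their weight shifts generate the source, and their images generate the bounded derived category.
\end{proof}

\section{Proof of Theorem~\ref{thmB}}\label{sec-B}

Let $C=\varepsilon R\varepsilon$.
This is the algebra of the simplicial pointed monoid of endomorphisms of the object $e-1$ of $\Pi$.
All of its weights are even, and reversal of paths gives $C\cong C^{\mathrm{op}}$.

By~\eqref{eq-image} and Lemma~\ref{lem-schur}(a), the $D$-module $\ex^dL$ corresponds to the $P$-module
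\[
 Y=P\otimes_S\ex^dL=N\ex^d(R\varepsilon).
\]
The dg algebra $N\Gamma^dC$ acts on $Y$ from the right.
The action map is the composite
\[
 N\Gamma^dC=N\Gamma^d\Hom_{A_0}(L,R\varepsilon)\longrightarrow\RHom_S(\ex^dL,Y)\simeq\REnd_P(Y),
\]
which is a quasi-isomorphism by Lemma~\ref{lem-schur}(b).

The odd weight part of $\REnd_P(Y)$ is therefore acyclic and may be discarded.
On the even part, passing from $D^{\mathrm{dg}}$ to $D$ introduces no signs, and it sends weight $w$ and homological degree $h$ to cohomological degree $w-h$.
So $\REnd_D(\ex^dL)$ is quasi-isomorphic to $N\Gamma^dC$, graded by weight minus height.
Proposition~\ref{prop-trivial} now gives the statement about cochains.
Taking cohomology gives $H^\ast(\cH_n)\cong\LG^d(\pi_\ast C)$.

It remains to check that $\pi_\ast C$ is as described in the introduction.
By the case $d=1$, it is $H^\ast(\cH_e)$, and it is also the $\Ext$ algebra of the simple module at an end vertex of $k\otimes Z$.
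Number the vertices from that end, write $Z_j$ for the indecomposable projectives, and write $\langle w\rangle$ for a shift of grading.
The minimal resolution of the simple module has successive terms
\[
 Z_1,\ Z_2\langle1\rangle,\ \dots,\ Z_{e-1}\langle e-2\rangle,\ Z_{e-1}\langle e\rangle,\ \dots,\ Z_1\langle2e-2\rangle,
\]
and then repeats with a shift of $2e$.
So $\pi_\ast C$ is free over $k[\xi]$ on $1$ and $\eta$.
Here the periodicity class $\xi$ has degree $2e-2$ and weight $2e$, and $\eta$ has degree $2e-3$ and weight $2e-2$.
The class $\xi$ is central, because $k\otimes Z$ is $(2e-2)$-periodic as a bimodule~\cite{BBK,EH}.
If $e\geq3$ then $\eta^2=0$ for degree reasons.
If $e=2$ then $k\otimes Z=k[c]/(c^2)$, whose $\Ext$ algebra is $k[\eta]$.
This proves Theorem~\ref{thmB}.

Corollary~\ref{corC} follows, since both of its rings are $\LG^d(k[\xi]\otimes\ex[\eta])$, and degree is congruent to height modulo $2$.\qed

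\section{Necklaces}\label{sec-necklaces}

In this section we replace the Hochschild complex of $P$ by a combinatorial object.

Let $\cL$ be the cyclic nerve of $\Pi$.
Its non-zero $r$-simplices, in the cyclic direction, are the cyclically composable strings of $r+1$ non-zero morphisms.
Its reduced homology is $\HH_\ast(Nk\Pi)$.
The edgewise subdivision $\mathrm{sd}_m\cL$ has $r$-simplices $\cL_{m(r+1)-1}$, and the cyclic group $C_m$ acts by rotating these strings through $r+1$ places.

\begin{defn}
Put $\cN_m=(\mathrm{sd}_m\cL)/C_m$ and $\cN=\bigvee_{m\geq1}\cN_m$.
The non-zero elements of $\cN_m$ are \emph{necklaces of length} $m$.
Repeating a string $a$ times defines an injection $\psi^a\colon\cN_m\to\cN_{am}$.
Every necklace is uniquely of the form $\psi^av$, where $v$ is \emph{primitive}, meaning that it is not a proper repetition.

Let $\Lambda$ be the ring of symmetric functions over $\bZ$, with power sums $\ps_i$ and Adams operations $\psi^a\ps_i=\ps_{ai}$.
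In each bidegree, let $\Lambda\langle\cN\rangle$ be the tensor product of one copy of $\Lambda$ for every primitive necklace $v$.
Write $f(v)$ for the element $f$ of the copy indexed by $v$.
Put $f(\psi^av)=(\psi^af)(v)$, and let $f(0)$ be the constant term of $f$.
A simplicial operator $\theta$ acts by the ring homomorphism $f(y)\mapsto f(\theta y)$.
If $f$ has degree $i$, then $f(y)$ has $i$ times the length and $i$ times the weight of $y$.
\end{defn}

These objects are bisimplicial, and we pass to the diagonal when taking homotopy or homology.

\begin{prop}\label{prop-necklaces}
$\HH_\ast(P)$ is isomorphic to the part of $\pi_\ast(k\otimes\Lambda\langle\cN\rangle)$ of length $d$, compatibly with weights.
\end{prop}

\begin{proof}
Hochschild complexes may be formed degreewise.
So we fix a simplicial degree of $\Pi$, omit it from the notation, and give an argument that is natural in it.

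\emph{Step 1: working relative to $S$.}
Let $M_r$ be the $(r+1)$-fold tensor power of $R$ over $A_0$.
The bar resolution of $\Gamma^dR$ relative to $S$ has $r$-th term $(\Gamma^dR)^{\otimes_S(r+2)}$.
By Lemma~\ref{lem-schur}(a), the Hochschild homology of $\Gamma^dR$ with coefficients in this term is $\HH_\ast(S;\Gamma^dM_r)$.

Now $M_r$ is the space of representations, with dimension vector $(d,\dots,d)$, of a quiver on $J$.
Its arrows are the composable strings of $r+1$ non-zero morphisms, and only finitely many are involved in any given weight.
The Cauchy formula and the tensor product theorem for Weyl filtrations~\cite[II.4]{Jan} give a filtration of $\Gamma^dM_r$ by bimodules $\Delta\otimes\Delta'$.
Here $\Delta$ and $\Delta'$ are left and right Weyl modules for $S$, and the multiplicities are independent of $k$.
The group $\HH_\ast(S;\Delta\otimes\Delta')=\Tor_\ast^S(\Delta',\Delta)$ is $k$ in degree $0$ if the highest weights agree, and is zero otherwise.

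So $\HH_\ast(S;\Gamma^dM_r)$ is concentrated in degree $0$, and its dimension in each weight is independent of $k$.
It follows that the Hochschild complex of $\Gamma^dR$ maps quasi-isomorphically onto its simplicial quotient $[r]\mapsto\HH_0(S;\Gamma^dM_r)$.

\emph{Step 2: invariants of quivers.}
The dual of $\HH_0(S;\Gamma^dM_r)$ is the space $I_r$ of polynomial functions of degree $d$ on $M_r$ that are invariant under $\prod_J\mathrm{GL}_d$.
Oriented cycles in our quiver, up to rotation, are precisely the necklaces of cyclic degree $r$.
Let $f(y)$ act as the symmetric function $f$ of the eigenvalues of the product of the matrices around $y$.
This defines a map
\begin{equation}\label{eq-donkin}
 \big(k\otimes\Lambda\langle\cN\rangle_r\big)_{\text{length }d}\longrightarrow I_r.
\end{equation}
Donkin's theorem~\cite{Don94} says that the invariants of a quiver are generated by the coefficients of the characteristic polynomials of its oriented cycles.
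So~\eqref{eq-donkin} is surjective.
Over $\bQ$ it is injective, since $d\times d$ matrices satisfy no trace identities of degree at most $d$~\cite{Pro}.
Dimensions are independent of $k$, so~\eqref{eq-donkin} is always an isomorphism.
The Hall inner product on $\Lambda$ is perfect over $\bZ$, and we use it to identify $\HH_0(S;\Gamma^dM_r)$ with the source of~\eqref{eq-donkin}.

\emph{Step 3: the simplicial operators.}
Everything in Step 2 is defined over $\bZ$, so it is enough to identify the operators over $\bQ$.
Write an element $z\in R$ as $\sum_xz(x)\,x$, where $x$ runs over the non-zero morphisms and $z(x)$ is a matrix.
The quotient map of Step 1 embeds $I_r$ in the polynomial functions of $(z_0,\dots,z_r)\in R^{r+1}$.
If $y$ is represented by the string $(x_0,x_1,\dots)$, then $\ps_1(y)$ is the function
\[
 \operatorname{tr}\big(z_0(x_0)\,z_1(x_1)\cdots z_r(x_r)\,z_0(x_{r+1})\cdots\big).
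\]
A simplicial operator $\theta$, in either direction, acts by multiplying cyclically adjacent variables $z_i$, by inserting $1$, or by applying a functor.
In every case, expanding the trace shows that $\theta^\ast\ps_1(y)$ is the sum of the traces of those strings that $\theta$ sends to a fixed representative of $y$.
Let $a(y)$ be the order of the stabiliser of such a representative in $C_m$.
Then
\[
 \theta^\ast\ps_1(y)=\sum_{\theta y'=y}\frac{a(y)}{a(y')}\,\ps_1(y'),
\]
and $\theta^\ast$ is multiplicative.

The elements $\ps_1(y)$ freely generate $\bQ\otimes\Lambda\langle\cN\rangle$.
They are orthogonal, they satisfy $\langle\ps_1(y),\ps_1(y)\rangle=a(y)$, and the Hall inner product is the induced pairing on the symmetric algebra.
The adjoint of $\theta^\ast$ is therefore the ring homomorphism $\ps_1(y')\mapsto\ps_1(\theta y')$, as required.
\end{proof}

\section{Proof of Theorem~\ref{thmA}}\label{sec-A}

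We now assume that $q\neq1$.
Then $e$ is the multiplicative order of $q$, so $e\neq0$ in $k$.
The algebras $D$ and $P$ are defined over $\bZ$, and in computations with them we may take $k$ to be a prime field.
All homology in this section has coefficients in $k$.

\subsection{Reducing to $P$}

\begin{lem}\label{lem-reduction}
We have $\HH_i(D)(w)^\ast\cong\HH_{w-i}(P)(w)$, where on the left $w$ is the internal degree.
Consequently $\HH^i(B_d)\cong\bigoplus_w\HH_{w-i}(P)(w)$.
\end{lem}

\begin{proof}
In total internal degree $w$, the Hochschild complexes of $D$ and $D^{\mathrm{dg}}$ differ in two ways.
There is a shift by $w$, and the last face of $b_0\otimes\dots\otimes b_i$ acquires the sign $(-1)^{|b_i|(w-1)}$.
So the coefficients are either unchanged, or twisted by the automorphism $b\mapsto(-1)^{|b|}b$.
This automorphism is conjugation by the unit $(\sum_j(-1)^j1_j)^{\otimes d}$ of $S$, so the twist does not affect homology.
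The first statement now follows from Theorems~\ref{thm-koszul}(b) and~\ref{thmD}.

For the second, $B_d$ is a symmetric algebra, so $\HH^i(B_d)\cong\HH_i(B_d)^\ast$.
Hochschild homology is invariant under derived equivalence, so Theorem~\ref{thm-EK} gives $\HH_i(B_d)\cong\HH_i(D)$.
\end{proof}

\subsection{The homology of the cyclic nerve and its quotients}
Closed paths in $\Pi$ have even weight.
Let $X_s$ be the realisation of the part of $\cL$ of weight $2s$.
It is a finite pointed complex with an action of the circle group $\bT$.
We use two standard properties of the cyclic nerve~\cite[\S\S1--2]{BHM}.
The part of $\cN_m$ of weight $2s$ realises to $X_s/C_m$.
The fixed space $X_s^{C_p}$ is a point if $p\nmid s$, and otherwise it is $X_{s/p}$ with $\bT$ acting through its $p$-th power map.

\begin{lem}\label{lem-cyclic-nerve}
Let $s\geq1$.
If $e\mid s$, then $\widetilde H_\ast(X_s)=0$.
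Otherwise $\widetilde H_\ast(X_s)$ is $k$ in degrees $\nu(s)$ and $\nu(s)+1$, and is zero elsewhere.
\end{lem}

\begin{proof}
By the case $d=1$ of Lemma~\ref{lem-reduction}, the group $\widetilde H_h(X_s)$ is dual to $\HH_{2s-h}(k\otimes Z)(2s)$.
The algebra $k\otimes Z$ is the trivial extension of the path algebra of $A_{e-1}$ with alternating orientation.
Grade trivial extensions by putting the dual bimodule in degree $1$.
On closed paths this grading is half of ours.

Derived equivalences pass to trivial extensions~\cite[Theorem~3.1]{Ric}, and the induced tilting complex is graded.
We may therefore use the linear orientation instead.
The algebra is then the path algebra of an oriented cycle with $e-1$ vertices, modulo the paths of length $e$.
Its Hochschild homology in grading $s$ comes from the closed paths of length $s(e-1)$.

The minimal bimodule resolution of this algebra is generated in degree $2j$ by the paths of length $je$, and in degree $2j+1$ by those of length $je+1$; see~\cite{Sko}.
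Write $s(e-1)=je+r$ with $0\leq r<e$, and let $\tau$ be the rotation operator on the space $k^{e-1}$ of closed paths of this length.
In grading $s$ the resulting complex has just two terms, each equal to $k^{e-1}$.
\begin{itemize}
\item If $e\mid s$, then $r=0$. The terms lie in degrees $2j$ and $2j-1$, and the differential is $1+\tau+\dots+\tau^{e-1}$. Since $\tau^{e-1}=1$, this has determinant $e\neq0$.
\item If $e\nmid s$, then $r>0$ and $j=s-\lfloor s/e\rfloor-1$. The terms lie in degrees $2j+1$ and $2j$, and the differential is $1-\tau$, whose kernel and cokernel are one-dimensional.
\end{itemize}
In the second case $2s-(2j+1)=\nu(s)$, which completes the proof.
\end{proof}

If $p>0$, put $\overline\cN=\cN/\psi^p\cN$, and if $p=0$, put $\overline\cN=\cN$.
Let $f_{m,s}(y)$ be the reduced Poincar\'e polynomial of the part of $\overline\cN$ of length $m$ and weight $2s$.

\begin{lem}\label{lem-quotients}
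Let $m,s\geq1$.
If $e\mid s$, then $f_{m,s}=0$.
Otherwise
\[
 f_{m,s}(y)=
 \begin{cases}
 (1+y)\,y^{\nu(s)}&\text{if }g(m,s)=1,\\[2pt]
 (1+y)\sum_{\nu(s/p)<h\leq\nu(s)}y^h&\text{if }g(m,s)>1.
 \end{cases}
\]
\end{lem}

\begin{proof}
If $m\neq0$ in $k$, then the space in question is $X_s/C_m$.
The group $C_m\subset\bT$ acts trivially on homology, so this space has the homology of $X_s$, and Lemma~\ref{lem-cyclic-nerve} applies.

Now let $p$ be a prime dividing $m$.
The space in question is $M/C_m$, where $M=X_s/X_s^{C_p}$.
Away from the base point, the stabilisers in $C_m$ have order prime to $p$.
So $\widetilde H^\ast(M/C_m)$ equals the Borel cohomology $\widetilde H^\ast_{C_m}(M)$.
Write $H^\ast(B\bT)=k[c]$.
The circle bundle $BC_m\to B\bT$ has Euler class $mc=0$, so the Gysin sequence gives
\[
 \widetilde H^\ast(M/C_m)\cong\widetilde H^\ast_\bT(M)\otimes H^\ast(\bT).
\]
In particular $\widetilde H_\bT^\ast(M)$ is finite-dimensional, and it remains to compute it.

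If $e\mid s$, then $X_s$ is acyclic.
So is $X_s^{C_p}$, because $p\nmid e$.
Hence $\widetilde H^\ast_\bT(M)=0$.

Suppose that $e\nmid s$.
The Serre spectral sequence for $\widetilde H^\ast_\bT(X_s)$ has two adjacent rows, which leaves two possibilities.
If $d_2\neq0$, the result is $k$ in degree $\nu(s)$.
If $d_2=0$, it is a free $k[c]$-module that is one-dimensional in each degree $\geq\nu(s)$.
When $p\nmid s$ we have $M=X_s$, and finite-dimensionality forces the first possibility.

When $p\mid s$, the circle acts on $X_s^{C_p}=X_{s/p}$ through its $p$-th power map.
The corresponding $d_2$ is a multiple of $p$, and so vanishes.
Thus $\widetilde H_\bT^\ast(X_s^{C_p})$ is one-dimensional in each degree $\geq\nu(s/p)$.
The restriction map
\[
 \widetilde H^\ast_\bT(X_s)\longrightarrow\widetilde H^\ast_\bT(X_s^{C_p})
\]
is an isomorphism in high degrees, since $\widetilde H^\ast_\bT(M)$ is finite-dimensional.
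Its source must therefore be free over $k[c]$, and so the map is injective.
Its cokernel is one-dimensional in degrees $\nu(s/p),\dots,\nu(s)-1$, and $\widetilde H^\ast_\bT(M)$ is this cokernel shifted up by one.
\end{proof}

\subsection{Freeness}
If $p=0$, put $V=\widetilde H_\ast(\overline\cN)$.
If $p>0$, let $V$ be the direct sum over $j\geq0$ of copies of $\widetilde H_\ast(\overline\cN)$, where in the $j$-th copy lengths and weights are multiplied by $p^j$.
Put $KV=\bigoplus_hK(V_h,h)$.

\begin{prop}\label{prop-free}
There is an isomorphism $\pi_\ast(k\otimes\Lambda\langle\cN\rangle)\cong\pi_\ast\Sym KV$ that preserves length and weight.
\end{prop}

\begin{proof}
Write $k\cN$ for the reduced free simplicial vector space on $\cN$.
If $p=0$, then $y\mapsto\ps_1(y)$ gives $\Sym(k\cN)\cong k\otimes\Lambda\langle\cN\rangle$, and we are done.

Let $k=\bF_p$.
Define $\omega_j\in\Lambda$ by the Witt relations $\ps_{p^j}=\sum_{l\leq j}p^l\omega_l^{p^{j-l}}$.
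The $p$-typical decomposition of the big Witt vectors says that $\bZ_{(p)}\otimes\Lambda$ is the polynomial ring on the $\psi^a\omega_j$ with $p\nmid a$ and $j\geq0$.
Also $\psi^pf\equiv f^p$ modulo $p$ for all $f\in\Lambda$.
So $k\otimes\Lambda\langle\cN\rangle$ is the polynomial ring on the $\omega_j(y)$ with $y\notin\psi^p\cN$, and $\omega_j(\psi^py)=\omega_j(y)^p$.

For a $k[\psi]$-module $M$, put $U(M)=\Sym(M)/(v^p-\psi v)$.
Let $\psi$ act on $k\cN$ by $\psi^p$.
The previous paragraph gives an isomorphism of simplicial algebras
\[
 k\otimes\Lambda\langle\cN\rangle\cong\bigotimes_{j\geq0}U(k\cN),
\]
in which $y$ in the $j$-th factor corresponds to $\omega_j(y)$.
It therefore suffices to show that $U(k\cN)\simeq\Sym K\widetilde H_\ast(\overline\cN)$.

The complex $N(k\cN)$ consists of free graded $k[\psi]$-modules, and its reduction modulo $\psi$ computes $\widetilde H_\ast(\overline\cN)$.
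Since $k[\psi]$ is a principal ideal domain, it is homotopy equivalent to a direct sum of complexes of two kinds:
\begin{enumerate}[(i)]
\item $k[\psi]$ in a single degree $h$;
\item $\psi^r\colon k[\psi]\to k[\psi]$ in degrees $h+1$ and $h$, with $r\geq1$.
\end{enumerate}
Their generators form a basis of $\widetilde H_\ast(\overline\cN)$.
In case (ii) we have $h\geq1$.
Indeed, $\cN$ is discrete in weight $0$, and it is connected in each positive weight by Lemma~\ref{lem-cyclic-nerve}.

The functor $U$ preserves homotopies and takes sums to tensor products.
On a summand of type (i) it gives $\Sym K(k,h)$.
On one of type (ii) it gives $\Sym K(k,h)$ with an $(h+1)$-cell attached along $x^{p^r}$, where $x$ is the generator.
The cycle $x^{p^r}$ is the image of a cycle of degree $h$ in $K(k,h)^{\otimes p^r}$.
The homotopy of that tensor power lies in degree $p^rh>h$, so the attaching map is null-homotopic.
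The algebra is therefore equivalent to $\Sym K(k,h)\otimes\Sym K(k,h+1)$, as required.
\end{proof}

\subsection{Conclusion}
We list a basis of $V$.
In weight $0$, each $\cN_m$ has $e-1$ non-zero points, and $\psi^p\colon\cN_m\to\cN_{pm}$ is bijective there when $p>0$.
So $V$ has $e-1$ basis elements of weight $0$ and degree $0$ in each length $m\geq1$.

Now let $s\geq1$ and $g=g(m,s)$.
The part of $V$ of length $m$ and weight $2s$ has Poincar\'e polynomial $\sum_{b\mid g}f_{m/b,\,s/b}(y)$.
Since $g$ is prime to $e$, Lemma~\ref{lem-quotients} shows that this vanishes if $e\mid s$.
If $e\nmid s$, the sum telescopes to
\[
 (1+y)\sum_{h=\nu(s/g)}^{\nu(s)}y^h.
\]

By Lemma~\ref{lem-reduction} and Propositions~\ref{prop-necklaces} and~\ref{prop-free}, $\HH^i(B_d)$ is the part of $\pi_\ast\Sym KV$ that has length $d$ and in which weight minus degree equals $i$.
Now $\Sym KV$ is a tensor product with one factor for each basis element of $V$.
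An element of length $m$ and weight $0$ contributes $(1-u^m)^{-1}$ to the generating function.
An element of length $m$, weight $2s>0$ and degree $h$ contributes $\Phi_h(u^mt^{2s},t^{-1})$.
The product of these factors is the formula of Theorem~\ref{thmA}.
Its last sentence follows by summing over blocks.\qed

\end{document}
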